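\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Qa}{\overline{\mathbb{Q}}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Sc}{\mathcal{S}}
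\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Algebraic Laurent expansions and complex multiplication]{Algebraic Laurent Expansions of Modular Forms and Complex Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Laurent expansion of a non-constant meromorphic modular form on an arithmetic Fuchsian group can be rescaled to have algebraic coefficients only at a CM point. For the modular group this answers a question of Katz on the values of $E_2^*$. We also show that the mock modular forms attached to weight two newforms without CM have transcendental coefficients. Both results come from a transcendence theorem for periods and quasi-periods of Hodge structures of K3 type over totally real fields. It is proved by extrapolation along a Hecke orbit in an orthogonal Shimura variety of large dimension.
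\end{abstract}
\maketitle

\section{Introduction}

The arithmetic theory of Laurent expansions of modular forms rests on one fact from the theory of complex multiplication. Let $\Gamma\subset\SL_2(\Rb)$ be an arithmetic Fuchsian group, co-compact or not. Let $g$ be a modular form of weight $k\in\Zb$ for $\Gamma$ which is meromorphic on $\Hb$ and at the cusps. Its Laurent expansion at $z_0\in\Hb$ is
\[
(1-w)^{-k}g(z)=\sum_{m\gg-\infty}a_mw^m,\qquad w=\frac{z-z_0}{z-\overline z_0}.
\]
We call the expansion \emph{algebraic} if there are $c,\lambda\in\Cb^\times$ with $a_m\in c\lambda^m\Qa$ for all $m$. The fact in question is that forms defined over $\Qa$ have algebraic expansions at CM points \cite{Shi75,Shi79}. It underlies the recursions of Rodriguez--Villegas and Zagier \cite{VZ93}, the non-vanishing results of O'Sullivan and Risager \cite{OR13}, and computations on Shimura curves \cite{VW14}. Bogo, Li and Schwagenscheidt \cite{BLS23} found two ways of computing these algebraic numbers for meromorphic forms.

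It is natural to ask whether any other point admits such a theory. For $\SL_2(\Zb)$ this comes down to the function
\[
s_2(z):=\frac{E_2^*(z)E_4(z)}{E_6(z)},\qquad E_2^*(z):=E_2(z)-\frac{3}{\pi\Im(z)},
\]
which takes algebraic values at CM points \cite[Appendix I]{Mas75}. Katz asked in 1976 whether this property characterizes complex multiplication among elliptic curves over $\Qa$ \cite[\S4.0]{Kat76}. Let $\omega_1,\omega_2$ be the periods of such a curve and $\eta_1,\eta_2$ its quasi-periods. The algebraicity of $s_2$ is then equivalent to a relation
\[
\overline\omega_1\eta_2-\overline\omega_2\eta_1=\alpha\,(\overline\omega_1\omega_2-\overline\omega_2\omega_1),\qquad\alpha\in\Qa .
\]
This relation is quadratic, so the theorems of Masser \cite{Mas75} and W\"ustholz \cite{Wus89} on linear relations do not apply. It is also compatible with Chudnovsky's lower bound $2$ for the transcendence degree \cite{Chu84}. We are not aware of any curve without CM for which it had been excluded.

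The purpose of this paper is to settle the question for every arithmetic group.

\begin{theorem}\label{thm:CM}
Let $g$ be a non-constant meromorphic modular form on an arithmetic Fuchsian group, and let $z_0\in\Hb$ be any point. If the Laurent expansion of $g$ at $z_0$ is algebraic, then $z_0$ is a CM point.
\end{theorem}

\begin{corollary}\label{cor:Katz}
If $j(z_0)$ is algebraic and $z_0$ is not a CM point, then $s_2(z_0)$ is transcendental.
\end{corollary}

One can say more about the expansions at algebraic points. Suppose that $\Gamma$ acts freely on $\Hb$, which can be arranged by passing to a subgroup of finite index. The curve $Y=\Gamma\backslash\Hb$ then has a unique model over $\Qa$.

\begin{theorem}\label{thm:alg}
Suppose that $z_0$ maps to a point of $Y(\Qa)$.
\begin{enumerate}
\item If $t\in\Qa(Y)$ is a local parameter at this point, then $\left|\frac{dt}{dw}(0)\right|$ is transcendental.
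\item Suppose that $z_0$ is not a CM point, that $k$ is even, and that $g(z)\,dz^{k/2}\ne0$ is defined over $\Qa$. If the order $m_0$ of $g$ at $z_0$ satisfies $m_0+k>0$, then $a_m\neq0$ for all $m\ge m_0$.
\end{enumerate}
\end{theorem}

The number in (1) is the covering radius of $Y$. Lang asked whether it is always transcendental \cite{Lan71}, and earlier results concern special base points \cite{WW85}. By (2), no Laurent coefficient $a_m$, $m\ge0$, of $\Delta$ vanishes at a non-CM point with algebraic $j$-invariant. This analogue of Lehmer's conjecture was proved in \cite{OR13} for generic points and for some CM points.

There is a parallel question for harmonic Maass forms. Bruinier, Ono and Rhoades \cite{BOR08} showed that suitably normalized $\xi$-preimages of CM newforms have holomorphic parts with algebraic coefficients (see also \cite{ELS22}). They expected transcendental coefficients in general. We confirm this in weight two.

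\begin{theorem}\label{thm:mock}
Let $g=\sum b(n)q^n\in S_2(\Gamma_1(N))$ be a newform without CM. Let $f$ be a harmonic Maass form of weight $0$ for $\Gamma_1(N)$ such that $\xi_0f$ is a non-zero multiple of $g$. Assume that the coefficients of negative index in the principal parts of $f$ are algebraic at every cusp. Then for $n\ge1$, the coefficient $c_f^+(n)$ of the holomorphic part is transcendental if and only if $b(n)\ne0$.
\end{theorem}

\begin{example}
The Poincar\'e series of weight $2$, level $11$ and index $-1$ has the coefficient
\[
-2\pi\sum_{c>0,\ 11\mid c}\frac{K(-1,1;c)}{c}\,I_1\Big(\frac{4\pi}{c}\Big)=-0.952086\ldots
\]
at $q$. Fonseca \cite{Fon20} showed that it equals
$\frac{\overline\omega_1\eta_2-\overline\omega_2\eta_1}{\omega_1\overline\omega_2-\overline\omega_1\omega_2}-1$
for the elliptic curve $X_0(11)$. It is therefore transcendental.
\end{example}

All these results follow from one statement about periods. Let $F$ be a totally real field. We call a quadratic space $T$ over $F$ of dimension $r\ge3$ \emph{admissible} if its signature at each real place is $(r,0)$ or $(r-2,2)$, and the second case occurs. A point $x$ of the associated Hermitian domain defines a Hodge structure of K3 type on $T$, with Mumford--Tate group $\MT(x)$. Suppose that $x$ gives an algebraic point of the Shimura variety. Then for each real embedding $\sigma$ of $F$, the space $T_\sigma:=T\otimes_{F,\sigma}\Cb$ has a de Rham $\Qa$-structure $T_{\sigma,\dR}$ (see Section \ref{subsec:shimura}).

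\begin{theorem}\label{thm:main}
Let $T$ be admissible and $x$ algebraic, and let $\gamma\in T$ and $\eta\in T_{\sigma,\dR}$. If the period $(\gamma,\eta)$ is algebraic, then $(a\gamma,\eta)=(\gamma,\eta)$ for all $a\in\MT(x)(\Cb)$.
\end{theorem}

\begin{remark}
This is what Grothendieck's period conjecture predicts for a single period $(\gamma,\eta)$. The case $(\gamma,\eta)=0$ is the one needed for Theorems \ref{thm:CM} and \ref{thm:mock}. We prove nothing about linear relations involving several vectors $\gamma$, and nothing about newforms of weight larger than two.
\end{remark}

To prove Theorem \ref{thm:main}, we reduce to $(\gamma,\eta)=0$ and add to $T$ a definite space $M$ of large dimension. The Hecke translates of $(x,\eta)$ are algebraic points of small height in a flat bundle over the Shimura variety of $T\oplus M$. The group $\SO(F\gamma\oplus M)$ fixes $\eta$, so its orbits are spheres contained in leaves of the connection. Siegel's formula shows that most of these spheres contain many well separated Hecke points. We construct a modular form which vanishes to high order along the leaves at the Hecke points of some level. It is then very small on most spheres, and Liouville's inequality forces it to vanish at most points of the next level. The large degree of these points does no harm, because many of their conjugates lie on such spheres too. The process never stops, and this contradicts the equidistribution of Hecke points.

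The extrapolation scheme goes back to Baker \cite{Bak66}, and division points were used in it for periods in \cite{Mas75,Wus89}. Modular correspondences appear in a transcendence proof in \cite{BDGP96}, and enlarging a quadratic space is a familiar device for theta lifts \cite{Bor98}. Our Schwarz lemma follows ideas of Bombieri \cite{Bom70} and Berndtsson \cite{Ber78}.

The paper is organized as follows. Section \ref{sec:prelim} collects facts on Shimura varieties and proves the Schwarz lemma. Section \ref{sec:spheres} treats the distribution of Hecke points. Theorem \ref{thm:main} is proved in Section \ref{sec:periods}, and the other results are deduced in Section \ref{sec:laurent}.

\section{Preliminaries}\label{sec:prelim}

We view $\Qa$ as a subfield of $\Cb$. Heights are absolute and logarithmic. We write $\Ab=F_\infty\times\Ab_f$ for the adeles of $F$. In Shimura data, groups over $F$ are viewed over $\Qb$ by restriction of scalars.

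\subsection{Shimura varieties and de Rham structures}\label{subsec:shimura}
Let $V$ be admissible and $G=\SO(V)$. Let $\Db_V$ be the product, over the indefinite places, of the Grassmannians of oriented negative planes. A point $x\in\Db_V$ gives a Hodge structure of weight $0$ on $V$. Its planes have type $\{(1,-1),(-1,1)\}$ and their complement has type $(0,0)$. The pair $(G,\Db_V)$ is a Shimura datum of abelian type \cite[\S2.3]{Del79}.

For a neat compact open $K\subset G(\Ab_f)$ and a representation $W$ of $G$ over $\Qa$, we have the Shimura variety and the flat bundle
\[
X_K=G(F)\backslash\Db_V\times G(\Ab_f)/K,\qquad \mathcal W=G(F)\backslash\Db_V\times W_\Cb\times G(\Ab_f)/K .
\]
The maps $z\mapsto[z,u,g]$ are the flat sections. We write $\Vc_\sigma$ for the bundle with fibre $V_\sigma$. The same definitions apply to Siegel data and to sub-data of either kind. We use the following facts (see \cite{Har85}, \cite[Chapter III]{Mil90} and \cite[\S5.2]{DLLZ23}).
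\begin{itemize}
\item[(S1)] The varieties $X_K$, the bundles $\mathcal W$ with their connection and Hodge filtration, and the right action of $G(\Ab_f)$ have canonical models over a number field independent of $K$.
\item[(S2)] These models are compatible with tensor products, morphisms of representations and morphisms of Shimura data.
\item[(S3)] In the Siegel case, the standard representation gives the de Rham homology of the universal abelian scheme.
\end{itemize}

We call $x$ \emph{algebraic} if $[x,1]\in X_K(\Qa)$. Morphisms of Shimura data preserve this property, and they reflect it when they are injective on each component of the domain. For algebraic $x$, the fibre of $\mathcal W$ at $[x,1]$ is a $\Qa$-structure $W_\dR$ on $W_\Cb$. By (S2), it depends only on $W$ as a representation of $\MT(x)$. Hence $\MT(x)$-equivariant maps respect de Rham structures, and $\MT(x)$-invariant vectors of $W$ lie in $W_\dR$.

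\subsection{The Galois action}\label{subsec:galois}
Let $V=T\oplus M$ with $T$ admissible and $M\neq0$ totally positive definite. Let $x_0\in\Db_T\subset\Db_V$ be algebraic and let $E$ be a sufficiently large number field. The fibre over $[x_0,1]$ of the tower for $\SO(T)$ is a torsor under $K\cap\SO(T)(\Ab_f)$. The Galois action on it defines a continuous homomorphism
\[
\rho:\Gal(\Qa/E)\to K\cap\SO(T)(\Ab_f).
\]
Let $u$ be an $E$-rational vector in the fibre at $[x_0,1]$ of $\Vc_\sigma$ or of the tangent bundle. By (S1), the vectors $[x_0,u,g]$ are algebraic and
\begin{equation}\label{eq:galois}
\tau[x_0,u,g]=[x_0,u,\rho(\tau)g]\qquad\text{for }\tau\in\Gal(\Qa/E),\ g\in G(\Ab_f).
\end{equation}

\begin{lemma}\label{lem:faltings}
Let $\pf$ be a prime with $F_\pf=\Qb_p$. Every subspace $U\subset T_\pf$ which is stable under $\rho_\pf$ is stable under $\MT(x_0)$.
\end{lemma}

\begin{proof}
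Let $\Gc$ be the identity component of the Zariski closure of the image of $\rho_p$. Choose a Hodge type datum with the same adjoint group as $G$, and a point $x_1$ of it with the same adjoint image as $x_0$. Then $x_1$ corresponds to an abelian variety over $\Qa$. By Faltings \cite{Fal83}, its connected $p$-adic monodromy group $\Gc_1$ is reductive and has the same centralizer as $\MT(x_1)$. The groups $\Gc,\Gc_1$ have the same adjoint image, and so do $\MT(x_0),\MT(x_1)$. An element centralizes a connected subgroup as soon as it does so in the adjoint group, since the commutators then lie in a finite group. So $\Gc$ is reductive and its centralizer commutes with $\MT(x_0)$.

By reductivity, $U$ is the sum of its radical $U_0$ and a $\Gc$-stable non-degenerate subspace $U_1$. Moreover, $U_0$ is in duality with a $\Gc$-stable isotropic subspace $U_0'\subset T_\pf$. The element of $G(F_\pf)$ acting by $2$ on $U_0$, by $1/2$ on $U_0'$ and by $1$ on their complement commutes with $\Gc$. So does the involution with $(-1)$-eigenspace $U_1$, which we multiply by a reflection of $M_\pf$ if necessary to make its determinant $1$. Both elements commute with $\MT(x_0)$, which therefore preserves $U_0$ and $U_1$.
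\end{proof}

\subsection{A Schwarz lemma}
Let $\Sph_\infty$ be a connected product of Euclidean spheres, of dimension $\delta$. Let $\Uc$ be a connected open neighborhood of $\Sph_\infty$ in the corresponding product of complex quadrics.

\begin{lemma}\label{lem:schwarz}
There is $c>0$ with the following property. Let $0<\varepsilon\le1$, and let $Z\subset\Sph_\infty$ be a set whose points have mutual distances at least $\varepsilon$. If $f$ is holomorphic on $\Uc$, satisfies $|f|\le1$ and vanishes to order at least $\mu$ on $Z$, then
\[
\log|f|\le-c\,\mu\,|Z|\,\varepsilon^{\delta-1}\qquad\text{on }\Sph_\infty .
\]
\end{lemma}

\begin{proof}
We may assume that $f$ is not constant, and we put $u=\log|f|$. Cover $\Sph_\infty$ by finitely many compact pieces, each inside a chart $\zeta$ in which $\Sph_\infty$ is given by $\Im\zeta=0$. One piece contains $\gg|Z|$ points of $Z$. Around them take disjoint balls of radius $c_0\varepsilon$, with a small constant $c_0$.

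Let $\omega$ be the Euclidean K\"ahler form of the chart. By Lelong's inequality, each ball has mass $\gg\mu\varepsilon^{2\delta-2}$ for $dd^cu\wedge\omega^{\delta-1}$. The function $\phi=(|\Im\zeta|^2+\varepsilon^2)^{1/2}$ is plurisubharmonic and bounded independently of $\varepsilon$. On the balls it satisfies $dd^c\phi\gg\varepsilon^{-1}\omega$. The Chern--Levine--Nirenberg inequality \cite[Chapter III, \S3]{Dem} now gives
\[
\mu|Z|\varepsilon^{\delta-1}\ll\int_{Q}dd^cu\wedge(dd^c\phi)^{\delta-1}\ll\|u\|_{L^1(Q')}
\]
for fixed compact sets $Q\subset Q'$. Finally, the negative plurisubharmonic functions on $\Uc$ with supremum $-1$ on $\Sph_\infty$ are bounded in $L^1_{\mathrm{loc}}$. Hence $\|u\|_{L^1(Q')}\ll-\sup_{\Sph_\infty}u$.
\end{proof}

\section{Hecke points on spheres}\label{sec:spheres}

\subsection{Lattices and double cosets}\label{subsec:lattices}
Let $T$ be admissible of dimension $r$, and let $\gamma\in T$ have totally positive norm. Let $M=F^n$ with the sum of $n:=3r+10$ squares. We put
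\[
V=T\oplus M,\qquad N=F\gamma\oplus M,\qquad C=N^\perp\subset T,
\]
\[
G=\SO(V)\ \supset\ H=\SO(N)\ \supset\ J=\SO(M).
\]
The quotient $H/J$ is the quadric $\Sph=\{v\in N:(v,v)=(\gamma,\gamma)\}$. The set $\Sph_\infty=\Sph(F_\infty)$ is a product of spheres, of dimension $\delta=n[F:\Qb]$.

Choose a prime $\pf$ with $F_\pf=\Qb_p$ and $p$ odd, such that $(\gamma,\gamma)\in\Zb_p^\times$ and $\gamma$ lies in a self-dual lattice $T_0\subset T_\pf$. Put $M_0=\Zb_p^n$ and $\Lambda_0=T_0\oplus M_0$. Fix a neat $K=\prod_wK_w$ with $K_\pf=\SO(\Lambda_0)$. Implied constants may depend on these data.

Choose an embedding $\iota:T_0\to M_0$ which multiplies the form by $-1$, and let $M_1\subset M_0$ be the complement of its image. For $t\in T_\pf$ write $t^\pm=t\pm\iota(t)$. The spaces $T_\pf^+$ and $T_\pf^-$ are isotropic and dual to each other. For a sublattice $R\subset T_0$ of finite index, with dual $R^\vee$, put
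\[
\Lambda_R:=R^+\oplus(R^\vee)^-\oplus M_1 .
\]
This lattice is self-dual and $\Lambda_R\cap T_\pf=R$. Fix $g_R\in G(F_\pf)$ with $g_R\Lambda_0=\Lambda_R$.

We will use Witt's theorem over $\Zb_p$: an isometry between primitive sublattices of a self-dual lattice extends to the whole lattice \cite[\S1.2]{Kit93}. In all our applications the complement contains a vector of unit norm, so the extension can be taken of determinant $1$.

\begin{lemma}\label{lem:witt}
Let $g\in G(F_\pf)$. If $g\Lambda_0\cap T_\pf=R$, then $g\in J(F_\pf)g_RK_\pf$. If $g\Lambda_0\cap C_\pf=R\cap C_\pf$, then $g\in H(F_\pf)g_RK_\pf$.
\end{lemma}

\begin{proof}
In the first case $g^{-1}$ and $g_R^{-1}$ embed $R$ primitively in $\Lambda_0$. So there is $\kappa\in K_\pf$ such that $g\kappa g_R^{-1}$ is the identity on $R$. In the second case, argue in the same way with $R\cap C_\pf$.
\end{proof}

Consider the finite sets
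\[
\Sc_R:=J(F)\backslash J(\Ab_f)g_RK/K,\qquad\Ac_R:=H(F)\backslash H(\Ab_f)g_RK/K .
\]
The first will index Hecke points and the second will index spheres. By Lemma \ref{lem:witt}, the set $\Ac_R$ depends only on $R\cap C_\pf$. Since $H$ is definite and $K$ is neat, all groups $H(F)\cap bKb^{-1}$ are trivial. Hence the invariant probability measures on $J(F)\backslash J(\Ab)$ and $H(F)\backslash H(\Ab)$ induce the uniform measures on $\Sc_R$ and $\Ac_R$. For the same reason, $h^{-1}\gamma\mapsto[hb]$ is a bijection from
\[
Z_R(b):=\{h^{-1}\gamma:\ h\in H(F),\ hb\in J(\Ab_f)g_RK\}\subset\Sph(F)
\]
onto the fibre of $\Sc_R\to\Ac_R$ over $[b]$. Another representative $b$ gives a rotated set.

\subsection{A second moment estimate}
We say that $R$ has \emph{level} $\ell$ if $p^{\ell+1}T_0\subset R\subset T_0$ and $(R,\gamma)\subset p^\ell\Zb_p$.

\begin{proposition}\label{prop:moment}
Let $R$ have level $\ell$, and put $m_R=|\Sc_R|/|\Ac_R|$ and $\varepsilon=p^{-\ell/\delta}$. Then the averages over $[b]\in\Ac_R$ of
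\[
\big(|Z_R(b)|-m_R\big)^2\qquad\text{and}\qquad\#\{(v,v')\in Z_R(b)^2:\ |v-v'|\le\varepsilon\}
\]
are both $O(p^{-\ell}m_R^2)$.
\end{proposition}

\begin{proof}
Put $K_H=H(\Ab_f)\cap g_RKg_R^{-1}$ and $\Omega=K_H\gamma=\prod_w\Omega_w\subset\Sph(\Ab_f)$. Only $\Omega_\pf$ depends on $R$. For $a\in H(\Ab_f)$ we have $Z_R(ag_R)=\Sph(F)\cap a\Omega$. For a continuous $\varphi\ge0$ on $\Sph_\infty$, put $\Phi=\varphi\otimes1_\Omega$ and
\[
\Theta(a)=\sum_{v\in\Sph(F)}\Phi(a^{-1}v),\qquad a\in H(F)\backslash H(\Ab).
\]
We split the Tamagawa measure of $\Sph(\Ab)$ so that $\Sph_\infty$ has volume $1$.

\emph{Step 1: Siegel's formula.}
Fix a non-degenerate Gram matrix of size $1$ or $2$, and sum a test function over the rational tuples with this Gram matrix. Siegel's formula \cite{Wei65} says that the average of this sum over $H(F)\backslash H(\Ab)$ is the product of the corresponding local integrals. In size $1$ it gives $\int\Theta=\vol(\Omega)\int\varphi$. In particular $m_R=\vol(\Omega)$.

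Push the measure $\Phi(v)\Phi(v')\,dv\,dv'$ forward to $\Ab$ by the scalar product. With the standard character $\psi$ of $\Ab/F$, its Fourier transform is
\[
\widehat\beta(\alpha)=\iint\Phi(v)\Phi(v')\,\psi(\alpha(v,v'))\,dv\,dv'.
\]
Let $\|\alpha\|=\prod_w\max(1,|\alpha|_w)$, and let $z$ be the idele equal to $p^{-2\ell}$ at $\pf$ and to $1$ elsewhere. In Step 2 we show that
\begin{equation}\label{eq:fourier}
|\widehat\beta(\alpha)|\ll m_R^2\,\|\varphi\|_2^2\,\|\alpha z\|^{-4}\qquad(\alpha\in\Ab).
\end{equation}
So $\widehat\beta$ is integrable, and the push-forward has a continuous density $\beta\ge0$ with compact support. By Siegel's formula, the pairs with $(v,v')=t\neq\pm(\gamma,\gamma)$ contribute $\beta(t)$ to $\int\Theta^2$. The remaining pairs satisfy $v'=\pm v$ because $N$ is definite, and they contribute at most $2m_R\|\varphi\|_2^2$.

For $\alpha\in F^\times$ the product formula gives $\|\alpha z\|\ge\max(p^{2\ell},\|\alpha\|)$. Also $\sum_{\alpha\in F}\|\alpha\|^{-3}<\infty$, since only $O(B^2)$ elements have $\|\alpha\|\le B$. In Step 3 we show that $m_R\gg p^\ell$. Poisson summation, $\sum_{t\in F}\beta(t)=\sum_{\alpha\in F}\widehat\beta(\alpha)$, then yields
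\begin{equation}\label{eq:second}
\int\Theta^2\le m_R^2\Big(\int\varphi\Big)^2+O\big(p^{-\ell}m_R^2\|\varphi\|_2^2\big).
\end{equation}
The choice $\varphi=1$ gives the first claim. For the second, take $0\le\varphi\le1$ equal to $1$ on a ball of radius $2\varepsilon$ and supported in a ball of radius $3\varepsilon$. After averaging over $H(F_\infty)$, each pair with $|v-v'|\le\varepsilon$ contributes $\gg\varepsilon^\delta=p^{-\ell}$ to $\Theta^2$. The right side of \eqref{eq:second} is $O(p^{-2\ell}m_R^2)$, and the second claim follows.

\emph{Step 2: proof of \eqref{eq:fourier}.}
The integral is a product of local integrals. By the Funk--Hecke formula, the operator with kernel $e^{iy(v,v')}$ on the unit $n$-sphere has eigenvalues $c_ni^jy^{-(n-1)/2}J_{j+(n-1)/2}(y)$ for $y>0$. These Bessel functions are bounded by $1$, so the operator has norm $\ll\max(1,y)^{-4}$. Taking the tensor product over the real places bounds the archimedean factor.

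At a finite place we normalize $\Omega_w$ to have volume $1$. The local factor is then at most $1$ in absolute value. For a probability distribution $u$ on a finite abelian group $A$ with a perfect pairing $\chi$, Parseval's identity gives
\begin{equation}\label{eq:bilinear}
\Big|\sum_{x,y\in A}u(x)u(y)\chi(x,y)\Big|\le|A|^{1/2}\max u .
\end{equation}
Let $w\ne\pf$ have residue field of order $q$, and let $|\alpha|_w=q^e>1$. Each residue class modulo $w^e$ has measure $\ll q^{-en}$ in $\Omega_w$. So the local factor is $\ll q^{e(n+1)/2-en}\le q^{-5e}$. For almost all $w$ the implied constant is at most $2$, and the factor is at most $q^{-4e}$.

At $\pf$, choose a basis $e_1,\dots,e_r$ of $R$ such that $e_1,\dots,e_{r-1}$ is a basis of $R\cap C_\pf$. Write $e_r=c+a\gamma$ with $c\in C_\pf$. Then $0\ne a\in p^\ell\Zb_p$. There are $e_1^*,\dots,e_r^*\in\Lambda_R$ with $(e_i,e_j^*)=\delta_{ij}$ and $(e_i^*,e_j^*)=0$. Indeed, this holds for the standard primitive embedding of $R$ into $r$ hyperbolic planes, and we apply Witt's theorem.

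The vectors $e_i,e_i^*$ with $i<r$ span a self-dual lattice. Let $\Lambda'\subset\Lambda_R$ be its complement. It lies in $N_\pf$ and has rank $n-r+2$, and the component of $e_r$ in $\Lambda'$ is primitive. The group $K_{H,\pf}$ contains $\SO(\Lambda')$, which is transitive on primitive vectors of a given norm. Hence the $K_{H,\pf}$-orbit of $e_r$ in $\Lambda_R/p^e\Lambda_R$ has $\gg p^{e(n-r+1)}$ elements. For $\kappa,\kappa'\in K_{H,\pf}$ we have
\[
(\kappa\gamma,\kappa'\gamma)=a^{-2}\big((\kappa e_r,\kappa'e_r)-(c,c)\big).
\]
If $|\alpha a^{-2}|_\pf=p^e>1$, then \eqref{eq:bilinear} bounds the local factor by $O(p^{e(n+r)/2-e(n-r+1)})=O(p^{-6e})$. Since $|\alpha a^{-2}|_\pf\ge|\alpha z|_\pf$, this proves \eqref{eq:fourier}.

\emph{Step 3: the volume.}
Put $\Lambda_N=\Lambda_R\cap N_\pf$. Suppose that $v=\gamma+pu/a$ lies on $\Sph(F_\pf)$, with $u\in\Lambda_N$. Replacing $e_r$ by $c+av=e_r+pu$ gives another primitive isometric embedding of $R$ in $\Lambda_R$. So $v\in\Omega_\pf$ by Witt's theorem.

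The invariant measure on $\Sph$ is $dv/d(v,v)$, and
\[
(v,v)-(\gamma,\gamma)=pa^{-2}\big(2(e_r,u)+p(u,u)\big).
\]
The linear form $(e_r,\cdot)$ maps $\Lambda_N$ onto $\Zb_p$, because $e_r^*\in\Lambda_N$. By Hensel's lemma,
\[
\vol(\Omega_\pf)\gg|p/a|_\pf^{n+1}\,|p/a^2|_\pf^{-1}\vol(\Lambda_N)\gg p^{\ell(n-1)}\vol(\Lambda_N).
\]
The lattices $\Lambda_N$ and $R\cap C_\pf$ are complements in a self-dual lattice, so their discriminants have the same valuation. As $R\supset p^{\ell+1}T_0$, we get $\vol(\Lambda_N)\gg p^{-\ell(r-1)}$. Thus $m_R\gg p^{\ell(n-r)}\ge p^\ell$.
\end{proof}

\subsection{Null sets}
Put $\Xc=G(F)\backslash G(\Ab)/K$.

\begin{proposition}\label{prop:null}
Let $\mathcal Y\subset\Xc$ be a closed set of measure zero which is stable under right translation by $J(F_\infty)$. For fixed $R$, the proportion of classes $[g]\in\Sc_{p^{2i}R}$ with $(1,g)\in\mathcal Y$ tends to $0$ as $i\to\infty$.
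\end{proposition}

\begin{proof}
Let $a\in G(F_\pf)$ act by $p^{\pm2}$ on $T_\pf^\pm$ and trivially on $M_1$. Then $a^i\Lambda_R=\Lambda_{p^{2i}R}$. Let $K'$ be the group of $\kappa\in\SO(\Lambda_R)$ with $\kappa\equiv1\bmod p$. We claim that
\[
\kappa a^i\Lambda_R\cap T_\pf=p^{2i}R\qquad(\kappa\in K').
\]
One inclusion follows from $a^i\Lambda_R\supset p^{2i}\Lambda_R$. For the other, consider the map sending $t$ to the $T_\pf^+$-component of $\kappa^{-1}t$. It is an isomorphism $R\to R^+$, because it is one modulo $p$. So $\kappa^{-1}t\in a^i\Lambda_R$ forces $t\in p^{2i}R$.

By Lemma \ref{lem:witt}, the proportion in question is therefore
\[
\int_{J(F)\backslash J(\Ab)}\int_{K'}1_{\mathcal Y}(j\kappa a^ig_R)\,d\kappa\,dj .
\]
Fix $j$. The pro-$p$ group $K'$ and the square $a$ lift to $\mathrm{Spin}(V)(F_\pf)$. By strong approximation, the points in the inner integral are the image, under a fixed local diffeomorphism, of the Hecke orbit of a fixed point in a fixed congruence quotient of $\mathrm{Spin}(V)(F_\infty)$. The degree of the Hecke operator tends to infinity with $i$. Such orbits equidistribute \cite{COU01,EO06}. As $\mathcal Y$ is closed and null, the inner integral tends to $0$. We conclude by dominated convergence.
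\end{proof}

\section{Periods of K3 type}\label{sec:periods}

In this section we prove Theorem \ref{thm:main}. It suffices to prove the following special case.

\begin{proposition}\label{prop:special}
Let $x_0\in\Db_T$ be algebraic. Suppose that $\gamma\in T$ has totally positive norm and lies in no proper $\MT(x_0)$-stable $F$-subspace. If $\eta\in T_{\sigma,\dR}$ and $(\gamma,\eta)=0$, then $\eta=0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:special}]
Add to $T$ an orthogonal line $Fe$, where $(e,e)$ is a positive integer so large that $\gamma'=\gamma+e$ has totally positive norm. The vector $\eta'=\eta-\frac{(\gamma,\eta)}{(e,e)}e$ lies in the de Rham structure and is orthogonal to $\gamma'$.

Let $T'$ be the smallest $\MT(x)$-stable $F$-subspace containing $\gamma'$. It is a sub-Hodge structure, hence non-degenerate. If it is totally definite, then $\MT(x)$ fixes $\gamma$ and there is nothing to prove. Otherwise $T'$ is admissible and $x$ induces an algebraic point of $\Db_{T'}$. By the proposition, the projection of $\eta'$ to $T'_\sigma$ vanishes. Thus $(a\gamma+e,\eta')=0$ for all $a\in\MT(x)(\Cb)$, which is the assertion.
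\end{proof}

For the rest of the section we assume that $\eta\ne0$ in Proposition \ref{prop:special}, and we use the notation of Sections \ref{subsec:galois} and \ref{sec:spheres}. Since $\eta\in C_\sigma$, \emph{the group $H$ fixes $\eta$}.

\subsection{The auxiliary modular form}
Let $X=X_K$ and $\nu=\dim X$. The boundary of the Baily--Borel compactification has codimension at least $2$. A suitable power $\Lc=(\Omega_X^\nu)^{\otimes e}$ extends to an ample bundle on it, and the Koecher principle holds \cite{BB66}. Taking $e$ large, we choose
\[
f_0,\dots,f_\nu\in H^0(X,\Lc),\qquad f_{\nu+1}\in H^0(X,\Vc_\sigma^\vee\otimes\Lc)
\]
over $\Qa$ with two properties. First, $f_1/f_0,\dots,f_\nu/f_0$ are algebraically independent on every component of $X$. Second, $f_{\nu+1}$ does not vanish identically on any component of $\Xc$ when we pull it back by
\begin{equation}\label{eq:map}
\Xc\to\Vc_\sigma,\qquad(g_\infty,g)\mapsto[g_\infty x_0,g_\infty\eta,g].
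\end{equation}
This is possible because $\Vc_\sigma^\vee\otimes\Lc$ is generated by global sections.

\begin{lemma}\label{lem:nonzero}
Let $P\neq0$ be a homogeneous polynomial. The zero set in $\Xc$ of the pull-back of $P(f_0,\dots,f_{\nu+1})$ by \eqref{eq:map} is closed, of measure zero, and stable under $J(F_\infty)$.
\end{lemma}

\begin{proof}
The group $J(F_\infty)$ fixes $x_0$ and $\eta$, and the pull-back is real-analytic. So it suffices to find a point in each component where it is non-zero. Choose a point at which $f_0f_{\nu+1}\ne0$ and the polynomial $P(1,f_1/f_0,\dots,f_\nu/f_0,\cdot\,)$ is non-zero. Translate it on the right by the connected stabilizer of $x_0$. This does not change $f_i/f_0$ for $i\le\nu$. The stabilizer is compact and fixes no non-zero vector of $V_\sigma$, so $f_{\nu+1}/f_0$ has mean zero on the orbit. Hence it is not constant, and it takes infinitely many values.
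\end{proof}

Realize the component $\Db^+$ of $x_0$ as a bounded domain in $\Cb^\nu$ with $x_0=0$. We choose the linear coordinates $z_i$ so that the vectors $\partial/\partial z_i$ are algebraic at $[x_0,1]$. We take $E$ so large that these vectors, $\eta$ and the $f_i$ are defined over $E$.

Let $f_i(z,g)$ be the value of $f_i$ on the flat section $[z,\eta,g]$, divided by $(dz_1\wedge\dots\wedge dz_\nu)^{\otimes e}$. For a homogeneous $P\ne0$ of degree $L$ with integer coefficients, put
\[
\Psi_g(z):=P\big(f_0(z,g),\dots,f_{\nu+1}(z,g)\big),\qquad\ord(g):=\ord_{z=0}\Psi_g .
\]
For $h\in H(F)$ we have $[z,\eta,g]=[hz,\eta,hg]$. Therefore
\begin{equation}\label{eq:key}
\ord_{z=h^{-1}x_0}\Psi_g=\ord(hg)\qquad(h\in H(F)).
\end{equation}
This is the only use of the hypothesis $(\gamma,\eta)=0$. The case $h\in J(F)$ shows that $\ord$ is a function on each $\Sc_R$.

Next we choose representatives of bounded complexity. Let $j_1,\dots,j_s$ represent the double cosets $J(F)\backslash J(\Ab_f)/(K\cap J(\Ab_f))$, and put
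\[
\Nc=\{g\in G(F_\pf)K:\ p\Lambda_0\subset g_\pf\Lambda_0\},\qquad\Bc_\ell=\bigcup_i j_i\,\Nc^{\ell+1}.
\]
The set $\Nc$ is compact, so $|\Bc_\ell/K|\le\exp(O(\ell))$. If $R\supset p^{\ell+1}T_0$, the chain of lattices $R+p^iT_0$ shows that $g_R\in\Nc^{\ell+1}$. Every class in $\Sc_R$ then has a representative in $\Bc_\ell$. Moreover $\rho(\tau)\Bc_\ell=\Bc_\ell$, since $\rho(\tau)$ lies in $K$ and commutes with $J(\Ab_f)$.

\begin{lemma}\label{lem:size}
Let $\ell\ge1$, $g\in\Bc_\ell$ and $L\le\exp(\ell^2)$. Let $\|P\|$ be the largest absolute value of a coefficient of $P$.
\begin{enumerate}
\item On a fixed compact subset of $\Db^+$ we have $|f_i(z,g)|\le\exp(O(\ell))$.
\item The condition $\ord(g)\ge L$ amounts to at most $L^\nu$ linear equations of height $O(L\ell^2)$ in the coefficients of $P$. They are defined over a number field of degree $\exp(O(\ell))$ which depends only on $\ell$.
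\item We have $\ord(\rho(\tau)g)=\ord(g)$ for $\tau\in\Gal(\Qa/E)$. If $|\alpha|=\ord(g)\le L$, then $\theta_\alpha(g):=\partial^\alpha\Psi_g(0)$ is algebraic of height $O(L\ell^2+\log\|P\|)$, and $\tau\theta_\alpha(g)=\theta_\alpha(\rho(\tau)g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Koecher principle, the $f_i$ define automorphic forms on $G(\Ab)$. Their moderate growth gives (1).

Cover $X$ by finitely many affine charts over $E$, each with \'etale coordinates $t_1,\dots,t_\nu$ and a basis of $\Vc_\sigma$. Let $u$ be $\eta$ or one of the $\partial/\partial z_i$. We claim that the coordinates of $[x_0,u,g]$ have height $O(\ell^2)$ in every chart containing it.

This vector is reached from one of the $[x_0,u,j_i]$ in $\ell+1$ steps, each along one of finitely many Hecke correspondences. The two projections of such a correspondence extend to the Baily--Borel compactifications and pull $\Lc$ back to the same bundle. So a step changes the height of the base point by $O(1)$, and all base points on the way have height $O(\ell)$. A step, or a change of chart, multiplies the coordinates in the fibre by a matrix of regular functions from a fixed finite list, evaluated at a point of height $O(\ell)$. This adds $O(\ell)$ to their height, and the claim follows. By \eqref{eq:galois}, these vectors are fixed by all $\tau$ with $\rho_\pf(\tau)\equiv1\bmod p^{2\ell+2}$. This gives the number field in (2).

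Let $A$ be the coordinate ring of the total space of $\Vc_\sigma$ over a chart, with a fixed finite set of generators. The connection lifts the $\partial/\partial t_i$ to commuting derivations $D_i$ of $A$, which differentiate along flat sections. After division by $(dt_1\wedge\dots\wedge dt_\nu)^{\otimes e}$, the $f_i$ lie in $A$. Let $Q$ be a monomial of degree $L$ in them and let $|\alpha|\le L$. By induction on $|\alpha|$, the element $D^\alpha Q$ is a polynomial of degree $O(L)$ in the generators. Its coefficients have a denominator $\exp(O(L))$ independent of $Q$, and their conjugates are bounded by $(2L)^{O(L)}$. Evaluation at $[x_0,\eta,g]$ gives (2), and \eqref{eq:galois} gives the invariance of $\ord$.

Finally, the first non-vanishing derivatives form a tensor. To pass from the coordinates $t$ to the coordinates $z$, we apply to it the $|\alpha|$-th symmetric power and the $eL$-th power of the determinant of $\frac{\partial t}{\partial z}(0)$. The entries of this matrix are the coordinates of the vectors $[x_0,\partial/\partial z_i,g]$. So the claim and \eqref{eq:galois} give the rest of (3).
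\end{proof}

Let $\ell_0$ be a large integer and put $L=\lfloor\exp(\ell_0^2)\rfloor$. No implied constant below depends on $\ell_0$. The conditions $\ord(g)\ge L$ for $g\in\Bc_{\ell_0}$ amount to $\exp(O(\ell_0))L^\nu$ linear equations over $\Qb$, whereas $P$ has $\gg L^{\nu+1}$ coefficients. By Siegel's lemma \cite[\S2.9]{BG06}, we can fix $P\ne0$ with
\begin{equation}\label{eq:siegel}
\log\|P\|\ll L\ell_0^2,\qquad\ord(g)\ge L\quad\text{for all }g\in\Bc_{\ell_0}.
\end{equation}

\subsection{Extrapolation}
Let $\Gc=\rho_\pf(\Gal(\Qa/E))\subset\SO(T_0)$, and let $W\subset T_0$ be the $\Zb_p$-span of $\Gc\gamma$. By Lemma \ref{lem:faltings} and the assumption on $\gamma$, it has full rank. Put $R_\ell=p^\ell W^\vee$. We take $\ell_0$ so large that $R_{\ell_0}\subset T_0$. Let $E_1/E$ be the finite extension cut out by the action on $W^\vee/pW^\vee$. For $\ell\ge\ell_0$, every lattice between $R_{\ell+1}$ and $R_\ell$ has level $\ell$ and is stable under $\Gal(\Qa/E_1)$.

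Let $d(R,\mu)$ be the proportion of classes in $\Sc_R$ with $\ord\ge\mu$. By Lemma \ref{lem:witt}, the map $g\mapsto\rho(\tau)g$ induces a bijection $\Sc_R\to\Sc_{\rho_\pf(\tau)R}$. Hence
\begin{equation}\label{eq:invariance}
d(aR,\mu)=d(R,\mu)\qquad(a\in\Gc).
\end{equation}

\begin{proposition}\label{prop:step}
Let $\ell_0$ be large enough and $\ell\ge\ell_0$. Let $R,R'$ be lattices between $R_{\ell+1}$ and $R_\ell$ with $R\cap C_\pf=R'\cap C_\pf$. Then for every real $\mu\le L$,
\[
d(R',\mu-L\ell^{-2})\ge d(R,\mu)-O(\ell^{-2}).
\]
\end{proposition}

\begin{proof}
Both $\Sc_R$ and $\Sc_{R'}$ map to $\Ac=\Ac_R=\Ac_{R'}$. By the first estimate of Proposition \ref{prop:moment}, both uniform measures push forward to measures within $O(p^{-\ell/2})$ of the uniform measure on $\Ac$, in total variation. Put $\varepsilon=p^{-\ell/\delta}$. We call $[b]\in\Ac$ \emph{good} if
\begin{itemize}
\item its fibre in $\Sc_R$ contains at least $\ell^{-2}m_R$ classes with $\ord\ge\mu$, and
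\item $Z_R(b)$ contains at most $\ell^2p^{-\ell}m_R^2$ ordered pairs at distance $\le\varepsilon$.
\end{itemize}
The classes with $\ord\ge\mu$ in fibres violating the first condition form a proportion at most $\ell^{-2}$ of $\Sc_R$. By Proposition \ref{prop:moment}, the second condition fails on a proportion $O(\ell^{-2})$ of $\Ac$. So a proportion at least $d(R,\mu)-O(\ell^{-2})$ of $\Sc_R$ lies over good classes. The same is then true of $\Sc_{R'}$.

The group $\Gal(\Qa/E_1)$ acts on $\Sc_{R'}$. Discard the orbits of which a proportion less than $\ell^{-2}$ lies over good classes. The remaining orbits still form a proportion at least $d(R,\mu)-O(\ell^{-2})$ of $\Sc_{R'}$. Let $g\in\Bc_\ell$ represent a class in one of them. It suffices to show that $\ord(g)\ge\mu-L\ell^{-2}$.

Suppose not, and choose $\alpha$ with $|\alpha|=\ord(g)$ and $\theta:=\theta_\alpha(g)\ne0$. For $\tau$ in a subset of measure at least $\ell^{-2}$ of $\Gal(\Qa/E_1)$, the element $b=\rho(\tau)g\in\Bc_\ell$ defines a good class. Fix such a $\tau$.

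The map $x:\Sph_\infty\to\Db^+$ given by $h^{-1}\gamma\mapsto h^{-1}x_0$ for $h\in H(F_\infty)$ is well defined and real-analytic. It extends holomorphically to a fixed neighborhood $\Uc$ as in Lemma \ref{lem:schwarz}, with relatively compact image. Put $f=(\partial^\alpha\Psi_b)\circ x$, so that $f(\gamma)=\tau\theta$. Lemma \ref{lem:size}(1), the bound \eqref{eq:siegel} and Cauchy's inequality give $|f|\le\exp(O(L\ell^2))$ on $\Uc$.

By \eqref{eq:key}, the function $f$ vanishes to order at least $\mu-|\alpha|>L\ell^{-2}$ at no fewer than $\ell^{-2}m_R$ points of $Z_R(b)$. By Tur\'an's theorem, these points contain an $\varepsilon$-separated set of size at least
\[
\frac{(\ell^{-2}m_R)^2}{\ell^2p^{-\ell}m_R^2}=\ell^{-6}p^\ell .
\]
Lemma \ref{lem:schwarz} now gives
\[
\log|\tau\theta|\le O(L\ell^2)-cL\ell^{-8}p^{\ell/\delta}\le-\tfrac c2L\ell^{-8}p^{\ell/\delta}.
\]
This holds for a proportion at least $\ell^{-2}/[E_1:\Qb]$ of the conjugates of $\theta$ over $\Qb$. So the height of $\theta^{-1}$, which equals that of $\theta$, is $\gg L\ell^{-10}p^{\ell/\delta}$. By Lemma \ref{lem:size}(3) it is $O(L\ell^2)$. This is impossible when $\ell_0$ is large.
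\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:special}]
By Nakayama's lemma, $W$ has a basis $a_1\gamma,\dots,a_r\gamma$ with $a_i\in\Gc$. For $0\le i\le r$ put
\[
R_{\ell,i}=\{t\in R_\ell:\ (t,a_1\gamma),\dots,(t,a_i\gamma)\in p^{\ell+1}\Zb_p\}.
\]
Then $R_{\ell,0}=R_\ell$ and $R_{\ell,r}=R_{\ell+1}$. The lattices $a_i^{-1}R_{\ell,i-1}$ and $a_i^{-1}R_{\ell,i}$ lie between $R_{\ell+1}$ and $R_\ell$. They differ only by a condition on $(t,\gamma)$, so they have the same intersection with $C_\pf$. Applying Proposition \ref{prop:step} and \eqref{eq:invariance} $r$ times, we obtain
\[
d(R_{\ell+1},\mu-rL\ell^{-2})\ge d(R_\ell,\mu)-O(\ell^{-2}).
\]
By \eqref{eq:siegel} we have $d(R_{\ell_0},L)=1$. The sum $\sum_{\ell\ge\ell_0}\ell^{-2}$ is arbitrarily small for large $\ell_0$. Hence $d(R_\ell,L/2)\ge1/2$ for all $\ell\ge\ell_0$. So for every $i$, at least half of $\Sc_{p^{2i}R_{\ell_0}}$ lies in the zero set of Lemma \ref{lem:nonzero}. This contradicts Proposition \ref{prop:null}.
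\end{proof}

\section{Laurent coefficients at non-CM points}\label{sec:laurent}

\subsection{The conjugate of the Hodge line}
After conjugation, $\Gamma$ is commensurable with the norm one units of an order in a quaternion algebra $B$ over a totally real field $F$, split at exactly one real place $\sigma$. The CM points are the fixed points of non-central elements of $B^\times$. The trace zero subspace $B^0$, with the reduced norm, is admissible. Its domain is $\Cb\setminus\Rb$, and the Hodge line at $z$ is spanned by
\[
Z(z)=\begin{pmatrix}z&-z^2\\1&-z\end{pmatrix}.
\]
The map $z\mapsto\Cb Z(z)$ identifies $\Pb^1(\Cb)$ with the conic of isotropic lines in $B^0_\sigma$.

We may shrink $\Gamma$ so that $Y=\Gamma\backslash\Hb$ is a finite \'etale cover of the component $\Gamma_0\backslash\Hb$ of a neat Shimura curve for $B^0$. The curve $\Gamma_0\backslash(-\Hb)$ is also a component, and it is the complex conjugate of the first. Since hyperbolic curves have at most one model over $\Qa$, the point $\overline z_0$ is algebraic whenever $z_0$ is. In this case we write $B^0_\dR(z_0)$ and $B^0_\dR(\overline z_0)$ for the two de Rham structures on $B^0_\sigma$.

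Choose $\vartheta\in F$ negative at $\sigma$ and positive at the other real places. Let $T=B$ with the form $(b,b')=\vartheta\tr(bb'^*)$, where $*$ is the canonical involution. This space is admissible. Let $x_0\in\Db_T$ be the negative plane $\Pi\subset M_2(\Rb)$ spanned by the matrices fixing $z_0$, with a suitable orientation. The group $\SO(T)$ consists of maps $b\mapsto g_1bg_2^{-1}$, and the resulting isogeny $\SO(T)\to\SO(B^0)^2$ sends $x_0$ to $(z_0,\overline z_0)$. So $x_0$ is algebraic if $z_0$ is. Multiplication is equivariant, so (S2) gives
\begin{equation}\label{eq:mult}
B^0_\dR(z_0)\cdot T_{\sigma,\dR}\cdot B^0_\dR(\overline z_0)\subset T_{\sigma,\dR}.
\end{equation}

\begin{proposition}\label{prop:antipode}
Let $z_0$ be algebraic. If $B^0_\dR(z_0)$ contains a non-zero multiple of $Z(\overline z_0)$, then $z_0$ is a CM point.
\end{proposition}

\begin{proof}
The space $B^0_\dR(\overline z_0)$ also contains such a multiple, since $Z(\overline z_0)$ spans its Hodge line. As $Z(\overline z_0)$ has rank one, \eqref{eq:mult} shows that $T_{\sigma,\dR}$ contains a non-zero multiple $\eta$ of $Z(\overline z_0)$. It has trace zero, so $(1,\eta)=0$.

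By Theorem \ref{thm:main}, the smallest $\MT(x_0)$-stable $F$-subspace $T_1$ containing $1$ is orthogonal to $Z(\overline z_0)$. Being real, it is also orthogonal to $Z(z_0)$, so it lies in $\Pi$. The Hodge structure rotates $\Pi$, hence $T_1\neq F$. Thus $\Pi$ contains a non-central element of $B$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:CM} and \ref{thm:alg}}
Consider the pairs $(y,u)$, where $y\in Y$ and $u$ is an isomorphism from the conic at $y$ to $\Pb^1$ which sends the Hodge line to $0$. By (S1), they form a variety over $\Qa$. Analytically, $u$ is a M\"obius function of $z$ vanishing at a lift of $y$. The connection turns $u$ into a formal coordinate of $Y$ at $y$, and this construction commutes with $\mathrm{Aut}(\Cb/\Qa)$. For even $k$ we have, with $y_0=\Im(z_0)$,
\begin{equation}\label{eq:differential}
\phi:=g(z)\,dz^{k/2}=(2iy_0)^{k/2}\sum_ma_mw^m\,dw^{k/2}.
\end{equation}

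\begin{proof}[Proof of Theorem \ref{thm:CM}]
Replacing $g$ by $g^2$, we may assume that $k$ is even. We first note two properties of $\phi$.

It has no meromorphic continuation across any point of $\Pb^1(\Rb)$. Otherwise it would be meromorphic at a fixed point of a hyperbolic element of $\Gamma$. Invariance would then force $\phi=c\,(d\zeta/\zeta)^{k/2}$, where $\zeta$ is a M\"obius coordinate linearizing this element. For $k=0$ this makes $g$ constant, and for $k\neq0$ it makes $\Gamma$ preserve a pair of points. Both are impossible.

Also, the stabilizer of $\phi$ in $\mathrm{PSL}_2(\Rb)$ is discrete. Indeed, it is a proper closed subgroup, and its Lie algebra is normalized by the Zariski dense group $\Gamma$.

Now let $y$ be the image of $z_0$ and put $u=\lambda w$. After scaling $g$, the expansion of $\phi$ in $u$ has algebraic coefficients. For $\tau\in\mathrm{Aut}(\Cb/\Qa)$, the rational differential $\phi^\tau$ then has the same expansion at $(y^\tau,u^\tau)$. Represent this pair by $(A^{-1}z_0,u\circ A)$, with $A\in\mathrm{PGL}_2(\Cb)$ and $A^{-1}z_0\in\Hb$. Then $\phi^\tau=A^*\phi$ on the connected set $\Hb\cap A^{-1}\Hb$.

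The first property, applied to $\phi$ and $\phi^\tau$, gives $A\Hb=\Hb$. By the second, the lattices $\Gamma$ and $A^{-1}\Gamma A$ lie in a common discrete group. So $A$ belongs to the commensurator of $\Gamma$, which is countable. Hence $(y,u)$ has a countable orbit under $\mathrm{Aut}(\Cb/\Qa)$, and it is defined over $\Qa$. In particular $z_0$ is algebraic, and the pole $\overline z_0$ of $u$ is a $\Qa$-point of the conic. We conclude by Proposition \ref{prop:antipode}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Katz}]
Choose $\Omega$ with $\Omega^2=E_6(z_0)/E_4(z_0)$. Then $E_4(z_0)/\Omega^4$ and $E_6(z_0)/\Omega^6$ are algebraic, and $E_2^*(z_0)/\Omega^2=s_2(z_0)$. The Laurent coefficients of $\Delta$ are $y_0^m(R_{12}^m\Delta)(z_0)/m!$, where $R_{12}^m$ is the iterated raising operator \cite{BLS23}. Moreover, $\pi^{-m}R_{12}^m\Delta$ is a polynomial of weight $12+2m$ in $E_2^*,E_4,E_6$ with rational coefficients. If $s_2(z_0)$ were algebraic, we would get $a_m\in\Omega^{12}(\pi y_0\Omega^2)^m\Qa$. This contradicts Theorem \ref{thm:CM}.
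\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
(1) The number in question is $\varrho=2y_0|t'(z_0)|$. Changing $t$ multiplies it by an algebraic number, so we may take $t$ on $\Gamma_0\backslash\Hb$. Let $\psi(z)Z(z)$ be a local generator of the Hodge line over $\Qa$. Its derivative with respect to $t$ has reduced norm $-(\psi/t')^2$. So $\psi/t'$ is algebraic at $z_0$, and $v:=t'(z_0)Z(z_0)$ lies in $B^0_\dR(z_0)$. The same argument with the parameter $\overline{t(\overline z)}$ gives $\overline v\in B^0_\dR(\overline z_0)$.

A direct calculation shows that $v\overline v=\varrho^2e_0$, where $e_0\in\Pi\otimes\Cb$ is an idempotent of rank one, and that
\[
vb\overline v=\vartheta^{-1}(b,\varrho e_0)\,\varrho e_0\qquad(b\in T_\sigma).
\]
By \eqref{eq:mult}, it follows that $\varrho e_0\in T_{\sigma,\dR}$. We have $(1,\varrho e_0)=\vartheta\varrho\neq0$, and the rotations of $\Pi$ act on $e_0$ by a non-trivial character. So $a\mapsto(a\cdot1,\varrho e_0)$ is not constant on $\MT(x_0)$. By Theorem \ref{thm:main}, $\varrho$ is transcendental.

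(2) Choose a pair $(y,u)$ over $\Qa$, with $y$ the image of $z_0$. Write $u=\lambda w/(1-s\lambda w)$ with $\lambda\in\Cb^\times$ and $s\in\Cb$. Then $u(\overline z_0)=-1/s$, so $s$ is transcendental by Proposition \ref{prop:antipode}. We have $\phi=\sum_{j\ge m_0}b_ju^j\,du^{k/2}$ with $b_j\in\Qa$ and $b_{m_0}\ne0$. Comparison with \eqref{eq:differential} gives
\[
(2iy_0)^{k/2}a_m=\lambda^{m+k/2}\sum_{j=m_0}^m\binom{m+k-1}{m-j}b_j\,s^{m-j}.
\]
The coefficient of $s^{m-m_0}$ is non-zero because $m_0+k>0$. Hence $a_m\ne0$.
\end{proof}

\subsection{Coefficients of harmonic Maass forms}
The first half of the next proof is the cohomological description of mock modular forms, as in \cite{Can14,Fon20}.

\begin{proof}[Proof of Theorem \ref{thm:mock}]
Let $A/\Qb$ be the abelian variety attached to $g$. The coefficient field $K_g$ acts on $A$ over $\Qb$, up to isogeny, and $H^1(A,\Qb)\subset H^1(X_1(N),\Qb)$ has dimension $2$ over $K_g$. Put $\omega=\sum\overline{b(n)}q^n\frac{dq}{q}$. The classes of $\omega$ and $\overline{g\,dz}$ span an eigenspace $\Hc$ of $K_g$ in $H^1(A,\Cb)$. Let $\omega,\omega'$ be a basis of its de Rham structure $\Hc_\dR$.

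The form $\partial f=df^+$ is a differential of the second kind, and $\overline\partial f$ is a non-zero multiple of $\overline{g\,dz}$. Their sum is exact. Hence the class of $\partial f$ spans $\Hc^{0,1}$. Write it as $\alpha\omega+\beta\omega'$ with $\beta\ne0$. Its de Rham pairing with $\omega$ is a sum of residues which involves only the principal parts of $f$, so $\beta$ is algebraic. The differential $\partial f-\alpha\omega$ has an algebraic class and algebraic principal parts, and it is therefore defined over $\Qa$. Thus
\[
n\,c_f^+(n)-\alpha\,\overline{b(n)}\in\Qa\qquad(n\ge1).
\]
It remains to show that $\alpha$ is transcendental.

Suppose it is algebraic. Then both Hodge lines of $\Hc$ are defined over $\Qa$. Let $F$ be the maximal totally real subfield of $K_g$, and let $\sigma$ be the embedding through which it acts on $\Hc$. Fix a polarization of $A$ over $\Qb$. Its involution $\dagger$ induces complex conjugation on $K_g$. The space
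\[
T=\{t\in\mathrm{End}_{K_g}H^1(A,\Qb):\ \tr t=0,\ t^\dagger=-t\},
\]
with the form $\det$, has dimension $3$ over $F$ and signature $(1,2)$ at every real place. By (S2) and (S3), its Hodge structure defines an algebraic point, and $T_{\sigma,\dR}=\mathfrak{sl}(\Hc_\dR)$. The endomorphism $\eta$ which acts by $1$ on $\Hc^{1,0}$ and by $-1$ on $\Hc^{0,1}$ therefore lies in $T_{\sigma,\dR}$.

Let $\gamma$ be the involution of $H^1(A,\Qb)$ induced by complex conjugation on $A(\Cb)$. It is $K_g$-linear, changes the sign of the polarization, and exchanges the two Hodge lines in every eigenspace. So $\gamma\in T$, it lies in the negative plane at every real place, and $(\gamma,\eta)=0$.

By Theorem \ref{thm:main}, the $F$-linear sub-Hodge structure generated by $\gamma$ is orthogonal to $\eta$. It is therefore a plane, and it is negative at every place. Its complement is spanned by a Hodge class $t$ with $t^2=-\det t\ne0$. Then $K_g[t]$ is a commutative semisimple algebra of Hodge endomorphisms of degree $2\dim A$. So $A$ is of CM type over $\Qa$, and $g$ has CM \cite{Rib77}. This contradicts the assumption.
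\end{proof}

\end{document}
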